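# Induced Disjoint Paths With Room to Spare

Claude

*Autonomous unpublished manuscript*

**Abstract.** Induced 2-Disjoint Paths is NP-complete, and Aboulker, Bonnet, Picavet, and Trotignon showed that it remains so in string graphs of bounded degree. We show that some slack makes the problem quasi-polynomial, in all graphs and for any fixed number of paths. For every $k$, we give a quasi-polynomial algorithm that finds $k$ mutually induced paths linking prescribed terminals in any $n$-vertex graph where these terminals can be linked by paths pairwise at distance at least $C_k\log^6 n$. In graphs of bounded degree, the running time is $n^{O(\log n)}$, and it is enough that some solution has no major vertex. In such graphs, we thus find an induced subdivision of any fixed graph whenever there is one without major vertices.

## 1 Introduction

Given a graph $G$ and terminal pairs $(s_1,t_1),\dots,(s_k,t_k)$, a *linkage* consists of vertex-disjoint paths $P_1,\dots,P_k$ such that $P_i$ joins $s_i$ to $t_i$. It is *induced* if the union of these paths is an induced subgraph of $G$. For fixed $k$, Robertson and Seymour find a linkage in polynomial time [20]. Finding an induced one, the Induced $k$-Disjoint Paths problem, is NP-complete already for $k=2$ [3].

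The usual response has been to restrict the graph. This succeeds for bounded genus [14] and for claw-free graphs [7], among other classes. Korhonen and Lokshtanov [15] asked about classes excluding an induced minor. Aboulker, Bonnet, Picavet, and Trotignon [1] answered that the case $k=2$ is NP-complete in bounded-degree string graphs, where it needs time $2^{\Omega(\sqrt n)}$ under the Exponential-Time Hypothesis. Requiring the paths to be farther apart does not help either [2].

We leave the graph arbitrary, and allow a gap between the solution that is promised and the one that is returned. A linkage is *$d$-far* if its paths are pairwise at distance at least $d$.

**Theorem 1.** *For every $k$, there are a constant $C_k$ and an $n^{O(\log^{13}n)}$-time algorithm that, given any $n$-vertex graph with $k$ terminal pairs, outputs an induced linkage or correctly reports that no linkage is $(C_k\log^6 n)$-far.*

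To our knowledge, no such algorithm was known in general graphs, even for $k=2$. One cannot just contract a partition into balls and call the algorithm of [20], since the paths it returns may run through adjacent balls.

For bounded degree, a local promise suffices. Let $S$ be an induced subgraph of $G$. A vertex outside $S$ is *major* if its neighbors in $S$ do not lie on a path of $S$ with at most three vertices. We call $S$ *clean* if it has no major vertex. In particular, clean linkages are induced.

**Theorem 2.** *For all $k$ and $\Delta$, there is an $n^{O(\log n)}$-time algorithm that, given an $n$-vertex graph of maximum degree at most $\Delta$ with $k$ terminal pairs, outputs an induced linkage or correctly reports that no linkage is clean. In the latter case, no linkage is $(6\log n+3)$-far.*

In the reduction of [1], the unused literals of a clause gadget are adjacent to both paths. Theorem 2 shows that every reduction to bounded-degree instances needs major vertices, unless NP has quasi-polynomial algorithms.

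The closest earlier results concern flows, where the pairing is not prescribed. Approximate versions of Menger's theorem for anticomplete paths hold in bounded-degree graphs [9, 10], and have been extended to further classes [6, 11]. The analogue for paths at distance three fails in general [17]. We use the result of [9] for Theorem 2. Our main difficulty is to preserve the pairing.

**Detecting induced subdivisions.** Many detection algorithms, such as the recognition of Berge graphs [5], first remove the major vertices of the sought subgraph, and then find it by an argument specific to the pattern. In bounded degree, we make the second step work for every pattern. This includes the subcubic graph whose detection is shown NP-complete in [1].

**Corollary 3.** *For every graph $H$ and every $\Delta$, there is an $n^{O(\log n)}$-time algorithm that finds an induced subdivision of $H$ in any $n$-vertex graph of maximum degree at most $\Delta$ that has a clean one.*

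**Outline.** The algorithm guesses a few subpaths of paths that it has computed, and deletes their other neighbors. We show that some guess either replaces a constant fraction of an unknown clean linkage, or splits it in a balanced way. Section 3 shows that the vertices used by all linkages are never well connected to each other. Section 4 shows how to increase connectivity with boundedly many subpaths, although the computed paths may cross the unknown linkage arbitrarily often. Section 5 combines the two, and Section 6 computes the paths.

**Open questions.** We do not obtain polynomial time, nor a constant gap in general graphs. We expect that both are possible.

**Conjecture 4.** *For every $k$, an induced linkage can be found in polynomial time in any graph that has a $3$-far linkage.*

## 2 Preliminaries

We write $[r]=\{1,\dots,r\}$, and logarithms are in base 2.

### 2.1 Linkages and separators

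Two vertex sets are *anticomplete* if they are disjoint and no edge joins them. A linkage always refers to the given terminal pairs. We assume that the terminals are distinct and pairwise non-adjacent. Indeed, a pair of equal or adjacent terminals can be served directly and its closed neighborhood deleted, and any other violation excludes an induced linkage.

A vertex is *irrelevant* if deleting it does not change whether a linkage exists. A *balanced separator* of $S\subseteq V(G)$ is a set $Y$ such that each component of $G-Y$ contains at most $2|S|/3$ vertices of $S$. An $A$–$B$ separator may intersect $A\cup B$.

### 2.2 Useful facts on walls and disjoint paths

We use walls and subwalls as in [12], and call their horizontal and vertical paths *rows* and *columns*.

**Theorem 5** (Unique Linkage Theorem [21, 13]). *If a graph with $k$ terminal pairs has exactly one linkage, and this linkage covers all vertices, then its treewidth is bounded by a function of $k$.*

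**Theorem 6** ([16]). *For every $g$ there is $p$ such that, if $S\subseteq V(G)$ has no balanced separator of size at most $p$, then $G$ has a $g$-wall whose columns extend from their top ends, by disjoint paths outside the wall, to vertices of $S$.*

This is the rooted grid theorem of [16], applied to the tangle whose small sides contain less than a third of $S$. The set $S$ has full rank in the matroid of this tangle [19, Section 12], which provides the roots.

**Theorem 7** ([20, (6.1)]). *Let $G$ have $k$ terminal pairs and a $K_{5k+1}$-minor model. There are a set $Y$ of at most $2k$ vertices and a component of $G-Y$ containing a branch set, such that every vertex of this component is irrelevant.*

**Theorem 8** ([12, 22]). *For all $k,t,h$ there is $g$ such that the following holds. If $G$ has a linkage for $k$ pairs and a $g$-wall $W$, then either $G$ has a $K_t$-minor model in which every branch set meets $t$ columns of $W$, or some linkage is disjoint from an $h$-subwall of $W$.*

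This is the usual combination of the Flat Wall Theorem [12] with the irrelevance of insulated vertices [22]. Deleting the apices cuts the linkage into boundedly many paths. One takes a large flat subwall away from their ends, and replaces each of its cells by the edges that the cell can realize. Every vertex inside sufficiently many concentric cycles is then irrelevant. Deleting these vertices one at a time leaves the cycles intact, so all of them can be avoided at once.

**Theorem 9** ([9]; see also [10]). *Given a graph of maximum degree $\Delta$, vertex sets $A,B$, and an integer $q$, one can find in polynomial time either $q$ pairwise anticomplete $A$–$B$ paths or an $A$–$B$ separator of size $O_\Delta(q)$.*

## 3 The vertices used by every linkage

Choosing a linkage that is minimal relative to a fixed subgraph, as we do below, is an idea from [22].

**Lemma 10.** *For every $k$ there is $p\ge1$ such that, if $G$ has a linkage for $k$ pairs and every linkage contains $S\subseteq V(G)$, then $S$ has a balanced separator of size at most $p$.*

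*Proof.* Let $h$ be large compared to $k$. Take $g$ from Theorem 8 with $t=5k+1$, and $p$ from Theorem 6. Suppose that the conclusion fails, and take the wall of Theorem 6.

Assume first that Theorem 8 gives a clique model. The branch set of Theorem 7 meets an extended column that avoids $Y$. So a vertex of $S$ is irrelevant, a contradiction.

Hence some linkage avoids an $h$-subwall $W'$. The extended columns contain $h$ disjoint *rays*, each going from $S$ to a neighbor of the top of a column of $W'$. Let $R$ be their union. Choose a linkage $L$ of $G-V(W')$ with fewest edges outside $R$, and set $J=L\cup R$.

Every linkage of $J$ has the same edges outside $R$ as $L$. Its symmetric difference with $L$ is thus an even subgraph of the forest $R$, so $L$ is the only linkage of $J$. Trim the pendant parts of the rays, suppress their other vertices outside $L$, and apply Theorem 5. It follows that $J$ has bounded treewidth.

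**A strip.** The graph $J$ has maximum degree at most 4 and at most $k$ components. Take a rooted tree-decomposition of bounded width in which, for each tree edge, the vertices appearing only below it induce a connected graph. Every node has boundedly many children. Walk down from the root, always toward the child with the most rays entirely below it. This gives nested separations $(A_1,B_1),\dots,(A_z,B_z)$ of bounded order, with $A_1\subseteq\dots\subseteq A_z$ and a whole ray strictly between any two consecutive ones. Here $z$ tends to infinity with $h$.

Keeping $z$ large, we may assume that all separations have the same order $j$, and that $j$ disjoint *rails* join the first separator to the last. Indeed, if a long block of separations of equal order is not so joined, then Menger's theorem gives a separation of smaller order within it. If this happens in all blocks, we restart with the smaller separations.

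Name each separator vertex after its rail. By the pigeonhole principle, we may also assume that all $A_i$ contain the same terminals, and that all $L\cap A_i$ have the same degrees and the same pairing on the terminals and named vertices. We then have the following property.

$(\ast)$ For $a<b$, replace the part of $L$ between separators $a$ and $b$ by any $j$ disjoint paths that join equally named vertices and meet $J$ only between these separators. The result contains a linkage.

In particular, the vertices of $S$ in the strip lie on the rails. By the pigeonhole principle and the Erdős–Szekeres theorem, we can select $j!\,(2j+1)$ rays, between distinct pairs of consecutive separators, that start on the same rail $P$ and reach $W'$ in monotone order. Divide the strip into $j!$ consecutive zones with $2j+1$ selected rays each.

**Avoiding a vertex.** In a zone, let $v\in S$ be the start of the middle ray. Join the first $j$ rays to the last $j$ rays by nested paths of $W'$, within the columns spanned by the zone. We obtain $j$ disjoint detours from the part of $P$ before $v$ to the part after $v$.

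The zone together with its detours has $j$ disjoint crossing paths that avoid $v$. Otherwise $v$ and $j-1$ other vertices separate its two sides. These vertices lie on the other rails, so they miss $P$ and some detour, which is absurd.

Each zone thereby defines a permutation of the rails. Two of the $j!+1$ prefix products coincide, so some non-empty interval of zones has the identity as product. By $(\ast)$, some linkage avoids a vertex of $S$, a contradiction. ∎

## 4 Rerouting with boundedly many subpaths

### 4.1 Strands, lanes, and plans

Let $P_1,\dots,P_r$ be pairwise anticomplete directed induced paths, called *strands*. Their vertices are *points*. We assume that every closed neighborhood $N[v]$ meets the strands within three consecutive points of one strand. The first point of $N[v]$, if there is one, is the *site* of $v$. Two points are *near* if they are at distance at most 10 on the same strand.

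We are also given pairwise anticomplete directed induced paths, called *lanes*. A lane *passes near* a point if it has a site near that point. We assume that at most $\varepsilon q$ lanes pass near any point, where $\varepsilon q\ge1$. Our hypotheses will provide families of at least $\delta q$ lanes.

In this section, *bounded* means bounded in terms of $r$, and of $|X|$ when a set $X$ is given. The bounds do not depend on $\delta,\varepsilon,q$. We always take $\varepsilon$ small enough in terms of these bounds and $\delta$. Thus we may discard boundedly many lanes, and all lanes passing near boundedly many points, at a negligible cost.

A *cut* $C=(c_1,\dots,c_r)$ has one point on each strand. Cuts are compared coordinatewise. A point $z$ of $P_i$ is *behind* $C$ if $z\le c_i$, and *beyond* $C$ otherwise. The *$C$-arrival* of a lane is its first vertex with a site beyond $C$; we say that it is on the strand of this site. The *$C$-prefix* is the part of the lane up to this vertex.

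A *plan from $C$* is a sequence of moves. It maintains a current cut, initially $C$, a set of *special* points, initially those of $C$, and a set of *gaps*, initially empty.

A *move* from the current cut $(c_i)$ consists of a set $I\subseteq[r]$, a permutation $\varphi$ of $I$, and, for every $i\in I$, points $c_i<x_i\le y_i$ and two consecutive subpaths of one lane:

- a *hop*, which ends at a vertex with site $x_i$;
- a *link*, which goes from that vertex to a vertex with site $y_{\varphi(i)}$.

If $x_i=y_i$, then $\varphi(i)=i$ and there is no link. Otherwise the points strictly between $x_i$ and $y_i$ form a new gap. In both cases, $x_i$ and $y_i$ become special, and $y_i$ replaces $c_i$ in the current cut. We require the following.

- **(M1)** The lanes of the move are distinct and were not used before. No two special points are near each other.
- **(M2)** If an inner vertex of a hop or link has a site, then this site lies in a gap and is not near the point following that gap. As an exception, the link of $i$ may have inner vertices with site $x_i$.
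- **(M3)** The set $I$ can be ordered so that the hop of each $i$ starts either at the first vertex of its lane, or at a vertex whose site $z$ is as follows. It is in no gap, is near no special point, and either is behind the previous cut or satisfies $c_l<z<x_l$ for some $l$ before $i$. We call $z$ a *take-off*.

Following strands, and taking the link at the start of each gap, gives $r$ *routes*. The *permutation of the plan* is the product of the permutations $\varphi$. It tells on which strand each route ends.

A move with $I=\{i\}$ and $x_i=y_i$ is an *advance*. An unused lane that passes near no special point yields an advance to its arrival for the current cut, if it has one. The hop starts at the last earlier vertex with a site outside the gaps, or else at the first vertex of the lane.

A plan *respects* a set $X$ of points if no gap meets $X$ and no special point created by the plan is near $X$.

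### 4.2 Building one move

The next proof uses stable matchings and their rotations [8], in the spirit of Pym's linkage theorem [18].

**Lemma 11.** *Consider a bounded plan with current cut $C$, a cut $F\ge C$, and $I=\{i:f_i>c_i\}$. For every $i\in I$, let $\mathcal B_i$ be a set of at least $\delta q$ lanes with $F$-arrival on $P_i$. The plan extends by a move on $I$ that uses only the $F$-prefix of one lane $B_i\in\mathcal B_i$ for each $i$, and in which $y_i$ is the site of the $F$-arrival of $B_i$.*

*If none of these lanes has a site behind $C$, then one of the chosen prefixes has, for all $i\in I$, no site before $x_i$ on $P_i$.*

*Proof.* Discard the used lanes, and those passing near a special point or a point of $F$. In each $F$-prefix, keep only the part starting at the last vertex whose site is behind $C$ and outside the gaps. Keep the whole prefix if there is no such vertex. A *visit* is a kept vertex with a site beyond $C$. Order the visits on each strand by site, breaking ties consistently with the direction of each lane.

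We define the visits *derived* from a sequence of distinct lanes. The least visit of a lane $B$ on each strand is derived from $(B)$. Now let $u$ be derived from a sequence not containing $B$. Consider the part of $B$ after its last visit that is on the strand of $u$ and smaller than $u$. The least visit of this part on each strand is derived from the sequence extended by $B$.

Choose the $B_i\in\mathcal B_i$ independently and uniformly. Boundedly many visits are derived from the chosen lanes. So with positive probability:

**(G)** No chosen lane passes near the site of a visit derived from a sequence of other chosen lanes.

Fix such a choice and ignore all other lanes. We seek visits $u_i$ on $P_i$, for $i\in I$, that belong to distinct lanes. Call a visit on $P_i$ *low* if it is at most $u_i$. We require each $u_i$ to be the last low visit of its lane. The arrivals meet this requirement. Take a solution with fewest low visits.

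If $u_i$ is preceded on its lane by a low visit, let the *parent* of $i$ be the index of the strand of the last such visit. The parent relation has no cycle or loop. Otherwise, for each $i$ on the cycle, we could select that preceding visit on the parent strand. This would be a solution with fewer low visits.

Let $T_i$ be the part of the lane of $u_i$ after the preceding low visit, or its whole kept part if $i$ has no parent. The only low visit of $T_i$ is $u_i$. By induction, the least visit of $T_i$ on each strand, and in particular $u_i$, is derived from the lanes of $i$ and its ancestors.

For $l\ne i$, let $v$ be the least visit of $T_i$ on $P_l$, if any. Then $v>u_l$, and their sites are not near. To see this, apply (G) to $v$ if $l$ is not an ancestor of $i$, and to $u_l$ otherwise. Likewise, the lane of $u_i$ does not pass near the site of $u_l$ when $l$ is the parent of $i$.

Let $x_i$ be the site of $u_i$. The hop goes to $u_i$ from the preceding low visit, or from the start of the kept part. The link goes from $u_i$ to the arrival.

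Either $x_i=y_i$ or $x_i\le f_i$, so (M1) holds. Ordering parents before children gives (M3). For (M2), an inner site behind $C$ lies in an old gap and is near no special point. An inner site beyond $C$, say on $P_l$, is at most $f_l$. It is also larger than $x_l$, unless $l=i$ and it equals $x_i$. In that case the tie-breaking rule puts the vertex on the link.

The lane of an index without parent satisfies the last assertion. ∎

### 4.3 Controlling the permutation

A cut $F\ge C$ is *$\delta$-supported from $C$* if each $P_i$ with $f_i>c_i$ has at least $\delta q$ $F$-arrivals.

A *sweep* from $C$ with threshold $\delta q$ starts with $F=C$. It repeatedly chooses a strand with at least $\delta q$ $F$-arrivals, and moves its point of $F$ one step forward. A step changes at most $\varepsilon q$ arrivals, all on that strand. Hence every cut of the sweep is $\delta/2$-supported.

Suppose that $F$ is supported from $C$ and that no lane passes near $C$. Let $F^+$ consist of the farthest site of an $F$-arrival on each strand, with $f_i^+=c_i$ if there is none. Fix lanes attaining these sites, called the *leaders*. We have $F^+\ge F$, and $F^+$ never decreases during a sweep.

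For a plan $\Pi'$ from $F^+$, let $X(\Pi')$ consist of the points of $F^+$, the take-offs of $\Pi'$, and the last site of each leader before its arrival.

**Lemma 12.** *In this setting, let $\Pi'$ be a plan from $F^+$ that uses no leader. Let $\Pi$ be a plan from $C$ that respects $X(\Pi')$, uses only $F$-prefixes, uses no leader and no lane of $\Pi'$, and ends at a cut $\ge F$. Then $\Pi$, followed by at most $r$ advances and by $\Pi'$, is a plan.*

*Proof.* The last cut of $\Pi$ lies between $F$ and $F^+$. Advance to $F^+$ along the leaders. Each hop starts at the last vertex that has a site before the arrival, or else at the first vertex. These hops have no inner sites.

Their take-offs are behind $F$, in no gap, and near no special point of $\Pi$. They are not near $F^+$ either: if $f_i>c_i$, then more than $\varepsilon q$ lanes arrive on $P_i$, so $f_i^+$ is not near $f_i$. The new special points and the take-offs of $\Pi'$ are valid because $\Pi$ respects $X(\Pi')$ and no lane passes near $C$. ∎

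**Lemma 13.** *Let $F$ be $\delta$-supported from $C$, let $X$ be a set of points, and let $\Sigma$ be a set of permutations of $[r]$ containing the identity. There is a bounded plan from $C$ that uses only $F$-prefixes, respects $X$, has all gaps behind $F$, ends at a cut $\ge F$, and has its permutation in $\Sigma$.*

*Proof.* Add the points of $F$ to $X$. Discard the lanes passing near $C$ or $X$ and those without an $F$-arrival. Replace the others by their $F$-prefixes. We use induction on $r!-|\Sigma|$.

**All permutations are allowed.** Let $D$ be the current cut, and suppose $d_h<f_h$. Consider only the unused lanes that end on $P_h$ and pass near no special point. There are at least $\delta q/2$ of them. They have sites beyond $D$ only on strands with $d_i<f_i$. On each such strand, let $z_i$ be the first point of $X$ beyond $D$.

Set $u=\delta q/(8r)$. Sweep from $D$ with threshold $4u$, stopping as soon as some $P_j$ has at least $u$ arrivals after $z_j$. Until then, a strand chosen by the sweep has more than $3u$ arrivals before $z_i$. So the sweep stays before each $z_i$, all considered lanes have an arrival, and the sweep can continue. When it stops, every strand that has moved retains at least $2u$ arrivals before $z_i$.

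Apply Lemma 11 to these arrivals. Then advance along a lane that arrives after $z_j$ and passes near no special point. These two moves respect $X$ and pass one of its points. After at most $2|X|$ moves we are done.

**Inductive step.** There is a sweep $C=F_0,\dots,F_m=F$ with threshold $\delta q/(2r)$. Indeed, lanes ending on a strand where $F$ has not been attained have their arrivals on such strands.

Consider any $b$, and any set $\Sigma'$ of $|\Sigma|+1$ permutations containing the identity. Induction gives a plan $\Pi(b,\Sigma')$ from $F_b^+$ for the data $\max(F,F_b^+)$, $X$, $\Sigma'$, avoiding the leaders of $F_b$. For $b=m$ we take the empty plan.

Let $\Pi_0$ be empty. For $b\ge1$, the first case gives a plan $\Pi_b$ from $C$ for the cut $F_b$, with some permutation $\pi_b$. We make it respect $X$ and all sets $X(\Pi(a,\Sigma'))$ with $a\in\{b-1,b\}$. We also make it avoid the lanes of these plans, the leaders of $F_{b-1}$ and $F_b$, and the lanes passing near $F_b$. For the remaining lanes, the $F_{b-1}$-prefix equals the $F_b$-prefix.

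By Lemma 12, each of $\Pi_b$ and $\Pi_{b+1}$ can therefore be continued by any $\Pi(b,\Sigma')$. Every resulting plan has the required properties, except possibly for its permutation.

If $\pi_m\in\Sigma$, we are done. Otherwise, since $\pi_0$ is the identity, there is $b$ with $\pi_b\in\Sigma$ and $\pi_{b+1}\notin\Sigma$. The set
$$\Sigma'=\{\mathrm{id}\}\cup\{\rho:\rho\circ\pi_{b+1}\in\Sigma\}$$
has $|\Sigma|+1$ elements. If $\Pi(b,\Sigma')$ has the identity permutation, precede it by $\Pi_b$. Otherwise precede it by $\Pi_{b+1}$. ∎

We can now either bypass a piece of $P_1$ while leaving it on its own route, or remove a piece altogether.

**Lemma 14.** *Let $C$ consist of the first points of the strands, and let $M=3(r!+1)$. Let $Z_1,\dots,Z_M$ be disjoint subpaths of $P_1-c_1$, in this order. Suppose that at least $\delta q$ lanes end at a vertex with a site on $P_1$ after $Z_M$. Then one of the following holds.*

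1. *There is a bounded plan from $C$, with the identity permutation, in which some $Z_u$ comes after all gaps of $P_1$ and before the last site of some hop.*
2. *There is a bounded family of gaps and links satisfying (M1) and (M2), with the identity permutation, in which some $Z_u$ lies in a gap.*

*Proof.* Keep only these lanes, and discard those passing near $C$. We start with an observation. Suppose that a sweep meets a cut $F$ such that some $Z_u$ lies strictly between $f_1$ and $f_1^+$. Then Lemma 13 with $\Sigma=\{\mathrm{id}\}$, and Lemma 12 with $\Pi'$ empty, give a plan as in the first outcome, from the initial cut of that sweep.

Sweep from $C$ to the end of $Z_M$. Let $D_j$ be the first cut containing the last point of $Z_{3j}$, and let $E_j=D_j^+$. By the observation, we may assume that $Z_{3j+2}$ is beyond $E_j$ for every $j\le r!$.

For such a $j$, take the lanes with $D_{j+1}$-arrival on $P_1$. Discard the leaders of $D_j$ and the lanes passing near $E_j$ or $E_{j+1}$. The *portion* of a remaining lane is the part of its $D_{j+1}$-prefix that starts at the last vertex with a site behind $E_j$, or the whole prefix if there is none.

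**For some $j$, at least half the portions have no site in $Z_{3j+2}$.** Use these portions as lanes, and sweep from $E_j$. When the sweep is about to enter $Z_{3j+2}$, there are arrivals on $P_1$, all after $Z_{3j+2}$. The observation gives a plan $\Pi'$ from $E_j$, which is also a plan for the original lanes. Apply Lemma 13 to $D_j$, $X(\Pi')$, and $\{\mathrm{id}\}$, avoiding the leaders and the lanes of $\Pi'$. Lemma 12 gives the first outcome.

**For every $j$, at least half the portions have a site in $Z_{3j+2}$.** Start each of these portions at a vertex with such a site. Sweep from $E_j$ to the end of $Z_{3j+3}$, and apply Lemma 11 to the empty plan from $E_j$. By its last assertion, $x_1$ is not after $Z_{3j+2}$. Hence $Z_{3j+3}$ lies in a gap.

All sites of the links lie between $E_j$ and $E_{j+1}$, and are near neither cut. Using different lanes for different $j$, we can therefore combine the gaps and links of any subset of these $r!$ moves. Some non-empty interval of them has the identity as product. This is the second outcome. ∎

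## 5 Finding an induced linkage when a clean one exists

An *$\varepsilon$-router* is a polynomial-time algorithm that, given a graph and vertex sets $A,B$, returns one of the following:

- $q\ge1$ pairwise anticomplete induced $A$–$B$ paths, such that each closed neighborhood meets at most $\varepsilon q$ of them;
- a list of $A$–$B$ separators.

A vertex of a clean linkage $L$ is *exposed* if it has a neighbor outside $L$. A *reduct* of $(G,L)$ is a pair $(G',L')$, where $G'$ is an induced subgraph of $G$ and $L'$ is a clean linkage of $G'$ whose exposed vertices are exposed in $(G,L)$.

Fix a router and $c\ge1$. We call $L$ *$c$-thin* if, for every reduct $(G',L')$, every list returned on a copy of an induced subgraph of $G'$ contains a separator with at most $c$ vertices of $L'$. This property passes to reducts.

**Theorem 15.** *For every $k$ there is $\varepsilon>0$ such that, given an $\varepsilon$-router and $c$, one can find an induced linkage in time $n^{O(c\log n)}$ whenever a $c$-thin clean linkage exists.*

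Each level of the recursion applies the following lemma.

**Lemma 16.** *For every $k$ there are $\varepsilon,\eta>0$ and $m_0$ such that the following holds. Suppose that $G$ has a clean linkage $L$ that is $c$-thin for an $\varepsilon$-router and has $m\ge m_0$ exposed vertices. In time $n^{O(c)}$, one can list candidates among which is one of the following.*

*(a) The graph $G'$ of a reduct with at most $(1-\eta)m$ exposed vertices.*

*(b) The graph $G'$ of a reduct $(G',L')$, a partition $(U_1,Z,U_2)$ of $V(G')$, and the ends and lengths of the components of $L'[U_2]$. Here $U_1$ and $U_2$ are anticomplete, $Z$ consists of unexposed vertices of $L'$, and each $U_i$ contains at most $(1-\eta)m$ exposed vertices.*

*Proof.* We describe a process guided by $L$, which the algorithm follows with $O(c)$ guesses of polynomial range. The *weight* of a set is its number of vertices exposed in $(G,L)$.

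**Frames.** A *frame* is an induced minor model of a bipartite graph $\Gamma$ in an induced subgraph $G^*$ of $G$. The two sides of $\Gamma$ are its *nodes* and its *threads*, and threads have degree 2. We identify vertices of $\Gamma$ with their branch sets. Some threads are *open*. They are subpaths of $L$, attached to one node through each end. Let $K$ be the union of all other branch sets. We require:

- **(F1)** The only vertices of $G^*-K$ with a neighbor in $K$ are the ends of the open threads.
- **(F2)** For $v\notin K$, the set $N[v]$ meets the open threads within three consecutive vertices of one of them.
- **(F3)** The terminals lie in distinct nodes, and $\Gamma$ has a linkage that contains all open threads.

The algorithm knows $G^*$, $\Gamma$, the branch sets in $K$, and the ends of the open threads.

Initially, the nodes are the terminals, the open threads are the interiors of the paths of $L$, and the other neighbors of the terminals are deleted. We *cut* an open thread by turning three consecutive inner vertices into a node and deleting their neighbors outside the thread.

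**Claim 17.** *Every linkage of $\Gamma$ yields a reduct whose graph can be computed. Its linkage contains the open threads that are used, and all its exposed vertices lie on them.*

*Proof of the Claim.* The linkage is induced in $\Gamma$, because threads have degree 2. In each of its maximal sequences of branch sets from $K$, take a shortest path between the relevant thread ends or terminals. Delete the rest of $K$ and the ends of the unused open threads. By (F1) and (F2), the resulting linkage is clean and has no exposed vertex in $K$. A vertex of an open thread that was unexposed in $(G,L)$ has degree 2, so it remains unexposed. ◇

**Marks.** Let $p$ be as in Lemma 10 and $N=7p$. Cut the heaviest thread into $N$ open threads of weight at least $m/(2kN)$, called *marks*. The node before a mark is its *anchor*, and the two together form a *stretch*.

A *refinement* is a frame obtained by replacing threads by paths, adding threads, and choosing a new mark in each stretch. Its size must be bounded in terms of $|V(\Gamma)|$. Each new mark must have at least a fraction of the old mark's weight, this fraction depending only on $|V(\Gamma)|$.

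For disjoint sets $A,B$ of anchors, let $\kappa(A,B)$ be the maximum number of disjoint $A$–$B$ paths in $\Gamma$. Refinements do not decrease these numbers.

If a linkage of $\Gamma$ avoids a mark, Claim 17 gives (a). Otherwise, by Lemma 10, the marks have a balanced separator of size at most $p$. Grouping the components that it leaves, we find sets $A,B$ of more than $p$ anchors each with $\kappa(A,B)\le p$.

Call a vertex of $\Gamma$ *reached* if, for every minimum $A$–$B$ separator $Y$, it lies in a component of $\Gamma-Y$ that meets $A$. It is enough to check this for the minimum separator closest to $A$. That separator misses a stretch anchored in $A$ and one anchored in $B$. So some mark is reached and some mark is not.

**Claim 18.** *With $O(c)$ guesses, we obtain (a), or (b), or a refinement in which either $\kappa(A,B)$ or the number of reached marks is larger.*

*Proof of the Claim.* Fix $\kappa(A,B)$ disjoint $A$–$B$ paths. Direct their open threads from $A$ to $B$, and the other open threads arbitrarily. Divide each mark into a first and a second half by weight. Let $a$ be a reached mark, and let $b$ be the second half of an unreached mark.

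Guess $O(c)$ *samples* on each of $a,b$, so that every subpath without a sample has at most a $1/(2c+2)$ fraction of the weight of $a$ or $b$, respectively. Run the router in $G^*-K$ between the two sample sets.

*The router returns separators.* Apply Claim 17 to the linkage of (F3), obtaining $L'$. One of the separators, say $Y$, has at most $c$ vertices of $L$, and hence of the open threads. Delete $Y\setminus V(L')$ and the neighbors of $Y\cap V(L')$ outside $L'$.

Set $Z=V(L')\cap(K\cup Y)$. Let $U_1$ consist of the remaining vertices that lie in a component of $G^*-K-Y$ containing a sample of $a$, and let $U_2$ be the rest. The path $a-Y$ has at most $c+1$ components, so at least half the weight of $a$ lies outside $U_2$. Likewise, at least half the weight of $b$ lies outside $U_1$. As $L'[U_2]$ has $O(c)$ components, we obtain (b).

*The router returns $q$ paths.* Use them as lanes, with sites on the open threads. At most $21\varepsilon q$ lanes pass near any point. Discard those passing near an end of an open thread or the midpoint of a mark. End each lane at its first vertex with a site in the second half of an unreached mark. Start it at the last earlier vertex with a site in a reached mark.

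At least $q/(2N)$ lanes end on the same mark $e$. Cut every other unreached mark at its midpoint, and make its second half the new mark. Take as strands $P_1=e$ and all open threads that are not marks. Apply Lemma 14 with subpaths $Z_1,\dots,Z_M$ in the first half of $e$, each having at least a $1/(3M)$ fraction of the weight of $e$.

Remove the gaps from the frame. For each link from site $x_i$ to site $y_l$, create a node consisting of the link, the point $x_i$, and the three points starting at $y_l$. The remaining parts of the strands become open threads. By (M1) and (M2), a new node is adjacent only to the open threads before and after it on its route. Since the permutation is the identity, each old thread is replaced by a route with the same ends.

Delete the neighbors of the new nodes that lie outside the frame. Then (F1)–(F3) hold again. In the second outcome of Lemma 14, some $Z_u$ has been removed, and Claim 17 gives (a).

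In the first outcome, we add some hops before making these deletions. Start with the hop ending after $Z_u$. By (M3), its take-off, if any, lies in the interval $(c_l,x_l)$ of an earlier hop. Continuing backward yields hops $H_1,\dots,H_t$ with the following properties:

- $H_1$ starts at the first vertex of its lane, so its first site is on a reached mark;
- $H_{i+1}$ takes off before the last site of $H_i$, on the same route;
- $H_t$ ends on the route of $e$, after $Z_u$.

The take-offs lie in distinct intervals $(c_l,x_l)$, so no two are near each other. Cut the frame at the first site of each $H_i$, and at its last site if no link starts there. In each case the node consists of the three points starting at the site. Make $H_i$ a thread, omitting its last vertex if that vertex starts a link. By (M2), (M3), and the choice of the first vertices of the lanes, this thread is disjoint from the other branch sets and adjacent exactly to its two nodes.

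Replace $e$ by the open thread containing the most weight of $Z_u$. Replace the mark cut by $H_1$ by its heavier part. We have obtained a refinement $\Gamma'$.

Suppose that $\kappa(A,B)$ is unchanged, and let $Y$ be a minimum separator of $\Gamma'$. It has exactly one vertex on each of the fixed paths, now subdivided, and no other vertex. Contracting the routes turns $Y$ into a minimum separator of $\Gamma$. Hence the reached marks stay reached, and the first node of $H_1$ is connected to $A$ in $\Gamma'-Y$.

If the first node of $H_i$ is so connected, then its last node either is so connected or belongs to $Y$. In both cases, everything strictly before the last node on its route is connected to $A$ in $\Gamma'-Y$, because routes on the fixed paths are directed toward $B$. By induction, this holds for the mark replacing $e$. So this mark is now reached. ◇

At most $N$ applications of Claim 18 increase $\kappa(A,B)$. There are at most $3^N$ pairs $(A,B)$, and we only treat a pair while $\kappa(A,B)\le p$. The process thus ends, with (a) or (b), after at most $N3^N(p+1)$ applications.

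All frame sizes and weight losses are bounded in terms of $k$ alone. This determines $\eta$ and $m_0$. We finally choose $\varepsilon$ small enough for every use of Lemma 14. ∎

*Proof of Theorem 15.* If $m<m_0$, guess the exposed vertices and their neighbors on $L$, and delete their other neighbors. Then $L$ is a union of components. Otherwise try all candidates of Lemma 16. In case (a), recurse on $G'$.

In case (b), build $G_1$ by replacing $U_2$ with new paths that have the ends and lengths of the components of $L'[U_2]$. This is a copy of $G'[U_1\cup V(L')]$, which is the graph of a reduct with at most $(1-\eta)m$ exposed vertices. Recursively find an induced linkage $L_1$ in $G_1$.

Let $G_2$ be the subgraph of $G'$ induced by $U_2$ and the vertices of $L_1$ in $U_1\cup Z$. Putting the original components in place of the new paths used by $L_1$ gives a linkage of $G_2$. This linkage is clean, and its exposed vertices are exposed vertices of $L'$ in $U_2$. So we can recurse on $G_2$, and the result is an induced linkage of $G$.

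We check every output, and stop the recursion at depth $O(\log n)$. Each call makes $n^{O(c)}$ recursive calls. ∎

## 6 Constructing the routers

For positive vertex weights $\ell$, let $\ell(Q)$ be the total weight of a path $Q$. We call $\ell$ *$R$-smooth* if the weights of adjacent vertices differ by a factor of at most $2^{1/R}$.

**Lemma 19.** *Let $\ell$ be $R$-smooth with $R\ge3$, and let $Q$ have minimum weight among the paths with its ends. Then $Q$ is induced and clean. Two vertices of $Q$ at distance $d\le R/5$ in $G$ are at distance at most $2d$ along $Q$.*

*Proof.* The path is induced as the weights are positive. A major vertex $v$ would bypass two vertices, each within distance 2 of $v$. Their total weight is at least $2\cdot2^{-2/3}\ell(v)>\ell(v)$, a contradiction.

Let $x,y\in V(Q)$ be at distance $d\ge1$. A shortest path between them weighs at most $(d+1)2^{d/R}\ell(x)$. If the subpath of $Q$ between them had at least $2d+2$ vertices, it would weigh at least $(2d+2)2^{-(2d+1)/R}\ell(x)$. This is larger, since $3d+1<R$. ∎

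To *straighten* a linkage with parameter $R$, replace each $P_i$ by a minimum-weight path for $\ell(u)=2^{\mathrm{dist}(u,P_i)/R}$. The new path weighs at most $n$, so it stays within distance $R\log n$ of $P_i$. For $d\ge3$, a $(2R\log n+d)$-far linkage thus becomes $d$-far and clean.

### 6.1 Bounded degree

*Proof of Theorem 2.* Apply Theorem 9 with $q=\lceil(\Delta+1)/\varepsilon\rceil$, and shorten the paths to induced ones. This is an $\varepsilon$-router whose separators have constant size. Every clean linkage is therefore $c$-thin for a constant $c$, and Theorem 15 applies. Straightening with parameter 3 gives the last assertion. ∎

### 6.2 General graphs

We select paths by multiplicative weights, as in approximate flow algorithms [4], and then remove the contacts between them.

*Proof of Theorem 1.* Take $\varepsilon<1$ from Theorem 15, and let $n\ge2$ be the order of the input graph. Set
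$$\lambda=\lceil\log n\rceil+2,\quad q=\lceil5\lambda/\varepsilon\rceil,\quad \sigma=q\lambda,\quad \mu=42\lambda,\quad w=10\mu^2,$$
$$R=200\sigma w,\qquad \theta=1-\frac1{2R},\qquad \rho=2R\lceil\log n\rceil=O(\log^5n).$$
We describe a router for graphs with at most $n$ vertices. If there is no $A$–$B$ path, it returns the empty separator.

**Spreading paths.** We try to choose $A$–$B$ paths $Q_1,\dots,Q_\sigma$ in turn. Let $h(v)$ be the number of paths chosen so far that come within distance $R$ of $v$. Set
$$\Phi=\sum_v2^{h(v)},\qquad \ell(u)=\sum_v2^{h(v)}\theta^{\mathrm{dist}(u,v)}.$$
These weights are $R$-smooth. If a minimum-weight $A$–$B$ path has weight at most $\Phi/(2\sigma)$, choose it. Since $\theta^R\ge1/2$, this increases $\Phi$ by a factor of at most $1+1/\sigma$.

Otherwise, let $f(u)$ be the minimum weight of a path from $A$ to $u$. Return the $O(n)$ distinct sets
$$Y_t=\{u:f(u)-\ell(u)<t\le f(u)\},\qquad 0<t\le\Phi/(2\sigma).$$
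Each is an $A$–$B$ separator, since it contains the first vertex with $f(u)\ge t$ of any $A$–$B$ path. Averaging over $t$ shows that, for every vertex set $W$, some $t$ satisfies
$$|Y_t\cap W|\le2\sigma\max_v\sum_{u\in W}\theta^{\mathrm{dist}(u,v)}.\tag{1}$$

**Removing contacts.** Suppose that all $\sigma$ paths were chosen. Then $\Phi\le en$, so every ball of radius $R$ meets at most $\lambda$ of them. Divide each $Q_i$ into *windows* of $w$ consecutive vertices, the last one possibly shorter. By Lemma 19, a ball of radius $10w$ meets at most $\mu$ windows.

For $i=1,\dots,\sigma$, we select vertices of $Q_i$. A vertex $v$ of $Q_i$ *sees* a window of an earlier path if $N[v]$ contains a vertex selected in that window. Scan each window of $Q_i$ from its start. Select the current vertex $v$. If a later vertex of the window sees a window seen by $v$, jump to the last such vertex. Otherwise go to the next vertex.

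Let $\Omega$ be the subgraph induced by all selected vertices. By induction on $i$, the selected vertices of a window of $Q_i$ are connected in $\Omega$ within distance $(i-1)w$ of this window. So $\Omega$ contains a path $Q_i'$ with the ends of $Q_i$ that stays within distance $\sigma w$ of $Q_i$.

A *junction* is an end of some $Q_i$, or a selected vertex that sees an earlier window. In any window, at most two selected vertices see a given earlier window. So each window contributes at most $2\mu+2$ junctions.

Let $J$ be the set of junctions, and call the components of $\Omega[N_\Omega[J]]$ *blobs*. A vertex outside the blobs has all its neighbors in $\Omega$ on its own path, so it has degree at most 2.

Any two vertices of a blob are at distance less than $w$ in the graph. Otherwise some ball of radius $w+1$ would contain at least $w/3>\mu(2\mu+2)$ junctions. Consequently each blob, and each other vertex, meets at most $\lambda$ of the paths $Q_i'$.

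Contract the blobs. By Menger's theorem, $\sigma/\lambda=q$ disjoint paths join the blobs containing the starts of the $Q_i$ to those containing their ends. These paths are pairwise anticomplete. Indeed, every edge has an end that is not a blob, and a path through this end uses all its edges.

Lift them to induced $A$–$B$ paths. By Lemma 19, a closed neighborhood contains at most $5\lambda\le\varepsilon q$ vertices of $\Omega$. We have thus described an $\varepsilon$-router.

**Thinness.** Suppose that $G$ has a $(20\rho\log n+2\rho+1)$-far linkage. Straighten it with parameter $10\rho$. We obtain a clean linkage $L$ that has at most $4\rho+1$ vertices in each ball of radius $\rho$.

Let $(G',L')$ be a reduct, and consider a ball of radius $\rho$ in an induced subgraph of $G'$. A shortest path from a vertex of $L'$ to the center can leave $L'$ only at an exposed vertex, and exposed vertices belong to $L$. Hence the ball contains at most $(4\rho+2)(2\rho+1)$ vertices of $L'$.

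Since $\theta^\rho\le1/n$, inequality (1) shows that $L$ is $c$-thin for $c=O(\sigma\rho^2)=O(\log^{12}n)$. Theorem 15 concludes the proof. ∎

## 7 Detecting induced subdivisions

*Proof of Corollary 3.* Let $S$ be a clean induced subdivision of $H$. Guess the set $X$ consisting of its branching vertices and of the interiors of its subdivided edges with at most two inner vertices. The components of $S-X$ are at most $|E(H)|$ paths. Guess their ends, which become the terminal pairs, and the neighbor of each end on its path.

Delete $X$, its non-terminal neighbors, and the neighbors of the terminals outside $S$. In the remaining graph, $S-X$ is a clean linkage. Theorem 2 finds an induced linkage, which together with $X$ forms an induced subdivision of $H$. ∎

## References

1. P. Aboulker, É. Bonnet, T. Picavet, N. Trotignon. Induced disjoint paths without an induced minor. arXiv:2502.05289, 2025.
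2. J. Baligács, J. MacManus. The metric Menger problem. arXiv:2403.05630, 2024.
3. D. Bienstock. On the complexity of testing for odd holes and induced odd paths. *Discrete Math.* 90, 1991.
4. N. Garg, J. Könemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. *SIAM J. Comput.* 37, 2007.
5. M. Chudnovsky, G. Cornuéjols, X. Liu, P. Seymour, K. Vušković. Recognizing Berge graphs. *Combinatorica* 25, 2005.
6. M. Chudnovsky, J. Codsi, Ajaykrishnan E S, D. Lokshtanov. Induced minors and coarse tree decompositions. arXiv:2603.11379, 2026.
7. J. Fiala, M. Kamiński, B. Lidický, D. Paulusma. The $k$-in-a-path problem for claw-free graphs. *Algorithmica* 62, 2012.
8. D. Gusfield, R. W. Irving. *The Stable Marriage Problem: Structure and Algorithms*. MIT Press, 1989.
9. P. Gartland, T. Korhonen, D. Lokshtanov. On induced versions of Menger's theorem on sparse graphs. arXiv:2309.08169, 2023.
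10. K. Hendrey, S. Norin, R. Steiner, J. Turcotte. On an induced version of Menger's theorem. arXiv:2309.07905, 2023.
11. Induced Menger beyond bounded degree. arXiv:2612.49474.
12. K. Kawarabayashi, R. Thomas, P. Wollan. A new proof of the flat wall theorem. *J. Combin. Theory Ser. B* 129, 2018.
13. K. Kawarabayashi, P. Wollan. A shorter proof of the graph minor algorithm: the unique linkage theorem. STOC 2010.
14. Y. Kobayashi, K. Kawarabayashi. Algorithms for finding an induced cycle in planar graphs and bounded genus graphs. SODA 2009.
15. T. Korhonen, D. Lokshtanov. Induced-minor-free graphs: separator theorem, subexponential algorithms, and improved hardness of recognition. SODA 2024.
16. D. Marx, P. Seymour, P. Wollan. Rooted grid minors. *J. Combin. Theory Ser. B* 122, 2017.
17. T. Nguyen, A. Scott, P. Seymour. Asymptotic structure. IV. A counterexample to the weak coarse Menger conjecture. arXiv:2508.14332, 2025.
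18. J. S. Pym. A proof of the linkage theorem. *J. Math. Anal. Appl.* 27, 1969.
19. N. Robertson, P. Seymour. Graph minors. X. Obstructions to tree-decomposition. *J. Combin. Theory Ser. B* 52, 1991.
20. N. Robertson, P. Seymour. Graph minors. XIII. The disjoint paths problem. *J. Combin. Theory Ser. B* 63, 1995.
21. N. Robertson, P. Seymour. Graph minors. XXI. Graphs with unique linkages. *J. Combin. Theory Ser. B* 99, 2009.
22. N. Robertson, P. Seymour. Graph minors. XXII. Irrelevant vertices in linkage problems. *J. Combin. Theory Ser. B* 102, 2012.
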